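\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Com}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\IC}{\mathcal C_{IC}}
\newcommand{\ICa}{\mathcal C_{IC1}}
\newcommand{\ICb}{\mathcal C_{IC2}}
\newcommand{\hin}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\kn}{\mathbin{\bar\wedge}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\spn}{span}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
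\newtheorem*{prob}{Problem}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Preserved curvature bounds]{The weakest lower curvature bounds preserved by the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how weak a lower curvature bound can be if the Ricci flow preserves it.
By a lower curvature bound we mean a proper closed convex $O(n)$-invariant set $F$ of curvature
tensors which is stable under adding positive multiples of the curvature tensor of
$S^2\times\R^{n-2}$. For $n\ge4$ and $F$ preserved by the Ricci flow on closed manifolds, we prove:
\begin{itemize}
\item[(1)] either $F$ is a lower bound for the scalar curvature, or $F$ implies nonnegative
isotropic curvature;
\item[(2)] if the Ricci curvature is bounded below on $F$, then $F$ implies that $M\times\R$ has
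nonnegative isotropic curvature.
\end{itemize}
Thus nonnegative isotropic curvature is a maximal invariant cone below nonnegative scalar curvature in every
dimension, and Brendle's sphere theorem is the strongest one given by an invariant cone which contains the
nonnegative curvature operators. In contrast, we construct an invariant cone strictly between nonnegative complex
sectional curvature and nonnegative sectional curvature. We also prove the converse of Hamilton's maximum principle for lower curvature bounds.
\end{abstract}

\maketitle

\section{Introduction}

Most applications of the Ricci flow to positively curved manifolds begin with a curvature condition
which the flow preserves, and a weaker condition leads to a stronger theorem.
Nonnegative scalar curvature is always preserved, but it does not control the full curvature tensor.
When $n=3$, Hamilton \cite{Ham82} showed that nonnegative Ricci curvature and nonnegative sectional curvature
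are preserved. Both statements fail in higher dimensions, see \cite{Ni04,BW07,Max11,BK23}.
Throughout this paper $n\ge4$.

Hamilton \cite{Ham86} proved that nonnegativity of the curvature operator is preserved, and B\"ohm and
Wilking \cite{BW08} proved that closed manifolds with $2$-positive curvature operator are space forms.
Weaker conditions come from the isotropic curvature of Micallef and Moore \cite{MM88}.
For an orthonormal four-frame and $\lambda\in[0,1]$, put
\begin{equation}\label{Ilambda}
\mathcal I_\lambda(R)=R_{1313}+\lambda^2R_{1414}+R_{2323}+\lambda^2R_{2424}-2\lambda R_{1234}.
\end{equation}
Let $\IC$ be the cone of curvature tensors with $\mathcal I_1\ge0$ for all frames, let $\ICa$ be the cone of those with
$\mathcal I_\lambda\ge0$ for all frames and all $\lambda$, and let $\ICb$ be the cone of those with nonnegative complex
sectional curvature. These cones express that $M$, $M\times\R$ and $M\times\R^2$, respectively, have nonnegative
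isotropic curvature. The cone $\IC$ is preserved, by Hamilton \cite{Ham97} for $n=4$ and by
Brendle--Schoen \cite{BS09} and Nguyen \cite{Ngu10} in general. Hence so are the other two.
They underlie the differentiable sphere theorems of Brendle--Schoen \cite{BS09} and Brendle \cite{Bre08},
and Brendle's Ricci flow with surgery \cite{Bre19}. They imply, in the order listed, nonnegative scalar, Ricci and sectional curvature.

One would like to know whether this sequence of improvements has come to an end.

\begin{prob}
Is there a Ricci flow invariant cone strictly between $\IC$ and the cone of nonnegative scalar curvature?
Can $\ICa$ be enlarged to an invariant cone which still implies nonnegative Ricci curvature, or $\ICb$ to one
which still implies nonnegative sectional curvature?
\end{prob}

The maximality of $\IC$ was studied in \cite{GMS13,RS15,RS16}, see also the survey \cite{Ric14}.
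Gururaja, Maity and Seshadri \cite{GMS13} treated the cones given by Wilking's Lie algebraic construction \cite{Wil13}.
They showed that these lie in $\IC$, and that each of them either gives a convergence theorem or admits connected sums.
Richard and Seshadri \cite{RS16} proved a maximality theorem for isotropic curvature in dimension four.
In \cite{RS15} they showed that an invariant cone which contains the Weyl tensors is the cone of nonnegative
scalar curvature. For $n\ge5$ they obtained the same conclusion if the cone contains the nonnegative curvature operators
and a nonzero conformally flat, scalar flat tensor. To our knowledge, the first question has remained open for $n\ge5$,
and the other two for $n\ge4$.

We answer all three questions. For the first two we need neither scale invariance nor the assumption that the new condition contains the old one.
Let $\A$ be the space of algebraic curvature tensors on $\R^n$, and let $E\in\A$ be the curvature tensor of $S^2\times\R^{n-2}$.
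We call a nonempty closed convex $O(n)$-invariant set $F\subsetneq\A$ a \emph{lower curvature bound} if
\[
F+tE\subset F\quad\text{for all }t\ge0.
\]
For a cone this just says that $E\in F$, which is the case if $F$ contains the nonnegative curvature operators.
We say that $F$ is \emph{preserved} if every Ricci flow on a closed $n$-manifold whose curvature lies in $F$
initially has curvature in $F$ at all later times.

\begin{theorem}\label{thmIC}
Let $F$ be a preserved lower curvature bound in dimension $n\ge4$. Then either $F\subset\IC$, or
$F=\{R:\scal(R)\ge c\}$ for some $c\in\R$.
\end{theorem}

For conditions which control the Ricci curvature we obtain more.

\begin{theorem}\label{thmIC1}
Let $F$ be a preserved lower curvature bound in dimension $n\ge4$. If the Ricci curvature is bounded below on $F$,
then $F\subset\ICa$.
\end{theorem}

It follows that Brendle's sphere theorem is optimal in the following sense.

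\begin{cor}\label{corsphere}
Let the cone $F$ be a preserved lower curvature bound in dimension $n\ge4$. Then exactly one of the following holds:
\begin{enumerate}
\item $F\subset\ICa$, and every closed manifold with curvature in $\Int F$ is diffeomorphic to a spherical space form;
\item the standard product $S^{n-1}\times S^1$ has curvature in $\Int F$.
\end{enumerate}
\end{cor}

The third question has the opposite answer.

\begin{theorem}\label{thmIC2}
For every $n\ge4$ there is a preserved closed convex $O(n)$-invariant cone which strictly contains $\ICb$ and consists of tensors
with nonnegative sectional curvature.
\end{theorem}

In \cite{GMS13,RS15,RS16}, invariance means invariance under Hamilton's ODE $\dot R=Q(R)$. By the maximum principle
this is sufficient for being preserved. For reaction--diffusion systems such a condition is also necessary \cite{CCS77},
but there the initial values can be chosen freely, while the curvature of a metric cannot. We prove necessity for lower curvature bounds.

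\begin{theorem}\label{thmconverse}
For a lower curvature bound $F$ the following are equivalent:
\begin{enumerate}
\item $F$ is invariant under Hamilton's ODE;
\item $F$ is preserved;
\item every Ricci flow on $S^n$ whose initial curvature lies in $\Int F$ has curvature in $F$ at all later times.
\end{enumerate}
\end{theorem}

\begin{cor}\label{corlost}
Let $n\ge4$, and let $F$ be a lower curvature bound which is not of the form $\{\scal\ge c\}$. Suppose that $F$ contains all
tensors with nonnegative sectional curvature, or all $3$-nonnegative curvature operators. Then there is a metric on $S^n$ with
curvature in $\Int F$ whose Ricci flow leaves $F$.
\end{cor}

\begin{rem}
Corollary \ref{corlost} applies to nonnegative sectional, Ricci, intermediate Ricci and bi-Ricci curvature,
to $k$-nonnegative Ricci curvature for $k<n$, and to $k$-nonnegative curvature operator for $3\le k<\binom n2$.
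For several of these conditions, examples with large symmetry groups were known on particular manifolds,
see \cite{Ni04,BW07,Max11,BK23,GZ24}.
\end{rem}

\begin{rem}
Our theorems make no claim about nonconvex conditions, or about two-sided pinching conditions, which exclude $E$.
\end{rem}

Lemma \ref{lemFS} uses a formula of Cui and Sun \cite{CS17}. Using an identity of Karcher \cite{Kar70}, they wrote $R_{1234}$ in terms of
sectional curvatures in such a way that the scalar curvature, minus a multiple of $\mathcal I_\lambda$, becomes a nonnegative combination of sectional curvatures.
They also treated $\mathcal I_\lambda$ as a single component of $R$ in a complex frame. This gave them sufficient conditions for $R\in\ICa$.
Read dually, their identity says that the curvature tensor of $\Com P^2\times\R^{n-4}$ is a positive
combination of six rotated copies of $E$. So we may add a large multiple of this tensor, or of a linear image of it, to any element of $F$,
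without leaving $F$ and without changing a chosen $\mathcal I_\lambda$. Averaging over the symmetries of the complex frame then reduces Hamilton's ODE to a
system which we can follow for a long time.

Section 2 contains notation and known results. Theorem \ref{thmconverse} is proved in Section 3.
Theorems \ref{thmIC} and \ref{thmIC1} and the two corollaries are proved in Section 4, and Theorem \ref{thmIC2} in Section 5.

\section{Preliminaries}

We collect here our conventions and the results which we use without proof.

Our sign convention is that $R_{ijij}$ is a sectional curvature. We regard $R\in\A$ as a symmetric operator on
$\Lambda^2\R^n=\mathfrak{so}(n)$, where the bivectors $e_{ij}=e_i\wedge e_j$, $i<j$, are orthonormal, and we put
$\hin RS=\tr(RS)$. The identity operator $I$ is the curvature tensor of the unit sphere. Let $\delta$ be the Euclidean metric, and let $\kn$ be
the Kulkarni--Nomizu product, normalized by $\delta\kn\delta=2I$. Under $O(n)$ we have the irreducible decomposition
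\[
\A=\R I\oplus\mathcal Z\oplus\mathcal W,\qquad \mathcal Z=\{\rho\kn\delta:\tr\rho=0\},\qquad\mathcal W=\{R:\Ric(R)=0\}.
\]

We extend $R$ and $\hin{\ }{\ }$ complex bilinearly, and write $R(\tau)=\hin{R\tau}{\bar\tau}$ for $\tau\in\Lambda^2\Com^n$.
Then $R\in\ICb$ means that $R(\tau)\ge0$ for all decomposable $\tau$ (see \cite{NW07}), and the Bianchi identity gives
\begin{equation}\label{complexframe}
\mathcal I_\lambda(R)=R\big((e_1+\sqrt{-1}e_2)\wedge(e_3+\sqrt{-1}\lambda e_4)\big).
\end{equation}

In evolving orthonormal frames the curvature of a Ricci flow satisfies
\begin{equation}\label{evolution}
\partial_t\Rm=\Delta\Rm+2Q(\Rm),
\end{equation}
where $Q:\A\to\A$ is the $O(n)$-equivariant quadratic map with
\begin{align}
Q(R)_{ijkl}&=\sum_{\beta,\gamma}\Big(\frac12R_{ij\beta\gamma}R_{kl\beta\gamma}+R_{i\beta k\gamma}R_{j\beta l\gamma}
-R_{i\beta l\gamma}R_{j\beta k\gamma}\Big),\label{Q}\\
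\Ric(Q(R))_{ik}&=\sum_{\beta,\gamma}R_{i\beta k\gamma}\Ric(R)_{\beta\gamma}.\label{RicQ}
\end{align}
We write $Q(R,S)$ for the associated symmetric bilinear map. As an operator, $Q(R)=R^2+R\#R$, where $\#$ is symmetric and bilinear, and
\begin{equation}\label{sharp}
2(A\#B)(\tau)=\tr\big(\ad_\tau^*A\ad_\tau B\big),\qquad \ad_\tau^*=-\ad_{\bar\tau}.
\end{equation}
See \cite{Ham86,BW08,Bre10,Wil13} for these formulas.

Let $F\subset\A$ be closed and convex. We say that $\xi\in\A$ \emph{supports} $F$ at $R\in F$ if $\hin{S-R}\xi\ge0$ for all $S\in F$.
The forward flow of a smooth vector field $X$ leaves $F$ invariant if and only if
\begin{equation}\label{tangent}
\hin{X(R)}\xi\ge0\quad\text{whenever $\xi$ supports $F$ at $R$},
\end{equation}
see \cite[Section 4]{Ham86}.

\begin{known}[Hamilton \cite{Ham86}]\label{Hamilton}
A closed convex $O(n)$-invariant subset of $\A$ which is invariant under the ODE $\dot R=Q(R)$ is preserved by the Ricci flow on closed manifolds.
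\end{known}

\begin{known}[Brendle \cite{Bre08}]\label{Brendle}
A closed manifold of dimension $n\ge4$ with $\mathcal I_\lambda>0$ for all orthonormal four-frames and all $\lambda\in[0,1]$ is diffeomorphic to a spherical space form.
\end{known}

We also use that the Ricci flow on a closed manifold depends continuously on the initial metric in the smooth topology, see \cite{BGI20}.

For a two-plane $\pi$ with unit bivector $\phi$, let $E_\pi=\phi\otimes\phi$. These tensors form the $O(n)$-orbit of $E$, and $\hin R{E_\pi}$ is the sectional
curvature $K(\pi)$ of $R$. We write $E_{ij}$ when $\phi=e_{ij}$. Let $\Pc$ be the convex cone generated by the $E_\pi$. It is closed, since its generators form a compact set of operators of trace one.

\begin{lem}\label{lemconvex}
Let $F$ be a lower curvature bound.
\begin{enumerate}
\item $\Pc$ is stable under pull-back by linear maps of $\R^n$, it contains $h\kn\delta$ for every symmetric $h\ge0$, and $I\in\Int\Pc$.
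\item $F+\Pc\subset F$, and $tI\in\Int F$ for all large $t$.
\item Let $\mathcal V$ be $\mathcal Z$ or $\mathcal W$. If $R_j\in F$, $t_j\to\infty$ and $R_j/t_j\to S\in\mathcal V\setminus\{0\}$, then $F+\mathcal V=F$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The pull-back of a decomposable two-form is decomposable. In an eigenbasis of $h$ we have $h\kn\delta=\sum_{i<j}(h_i+h_j)E_{ij}$.
A nonzero element $\xi$ of the dual cone of $\Pc$ has nonnegative sectional curvature, so $\hin I\xi>0$. Hence $I\in\Int\Pc$.

(2) The first claim follows from $O(n)$-invariance. If $R\in F$, then $tI-R\in\Int\Pc$ for large $t$.

(3) The set $F_\infty=\{S':F+sS'\subset F\text{ for all }s\ge0\}$ is a closed convex $O(n)$-invariant cone.
It contains $S$, because $(1-s/t_j)R+(s/t_j)R_j\to R+sS$. A linear functional which is nonnegative on $F_\infty$ is nonnegative on the orbit of $S$, and has mean value zero there.
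So it vanishes on the span of the orbit, which is $\mathcal V$. Therefore $\mathcal V\subset F_\infty$.
\end{proof}

\section{A converse to the maximum principle}

The purpose of this section is to prove Theorem \ref{thmconverse}. The following lemma produces metrics for which the diffusion term in \eqref{evolution} gives no help.

\begin{lem}\label{lemmetric}
Let $F$ be a lower curvature bound and $R\in\partial F$. Suppose that $F$ contains the closed ball of radius $\varrho>0$ about $R+\varrho\xi$, where $\abs\xi=1$.
Then there are a metric $g$ on $S^n$, a point $o$ and an orthonormal frame at $o$ such that
\[
\Rm(o)=R,\qquad\hin{\Delta\Rm(o)}\xi=0,
\]
and $g$ is a smooth limit of metrics with curvature in $\Int F$.
\end{lem}

\begin{proof}
A supporting hyperplane of $F$ at $R$ also supports the ball, so $\xi$ supports $F$ at $R$. Since $R+I\in\Int F$, we have $\hin I\xi>0$.
If a metric $g$ has curvature components $\mathbf R_g$ in an orthonormal frame $\{X_i\}$, then $\psi^{-2}g$ has the components
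\begin{equation}\label{conformal}
\mathbf R_{\psi^{-2}g}=\psi^2\mathbf R_g+\psi\,\nabla^2\psi\kn\delta-\abs{\nabla\psi}^2I
\end{equation}
in the frame $\{\psi X_i\}$. Below, $D$ denotes Euclidean differentiation.

\emph{Step 1: the metric near $o$.}
Near $o=0\in\R^n$ let $(g_0)_{ij}=\delta_{ij}-\frac13\sum R_{ikjl}x^kx^l$. The coordinates are normal for $g_0$, and its curvature at $0$ is $R$.
We use the frame obtained from the standard basis at $0$ by radial parallel transport. Since $x\mapsto-x$ is an isometry, $\mathbf R_{g_0}$ is an even function of $x$.

The constant coefficient operator $Lh=\hin{D^2h\kn\delta}\xi$ is nonzero, because $L\abs x^2=4\hin I\xi$.
It maps the homogeneous polynomials of degree $k+2$ onto those of degree $k$. Indeed, its adjoint for the inner product $(h,h')\mapsto h(D)h'$
is multiplication by a nonzero quadratic form, which is injective.

Put $g_1=(1+h_4+h_6)^{-2}g_0$ and $S=\mathbf R_{g_1}-R$, where $h_j$ is a homogeneous polynomial of degree $j$.
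Choose $h_4$ so that $-Lh_4$ is the quadratic Taylor term of $\hin{\mathbf R_{g_0}}\xi$, and $h_6$ so that $Lh_6=N\abs x^4$.
By \eqref{conformal}, there is a constant $C$ independent of $N$ such that
\[
\abs S\le C\abs x^2+O(\abs x^4),\qquad \abs{\hin S\xi-N\abs x^4}\le C\abs x^4+O(\abs x^6).
\]
Fix $N$ large. Then $\abs S^2\le2\varrho\hin S\xi$ near $0$, so $\mathbf R_{g_1}$ lies in the given ball, hence in $F$.
The connection forms of our frame differ from those of the radially parallel frame of $g_0$ by $O(\abs x^3)$. Thus, for $g_1$,
\[
\hin{\Delta\Rm(0)}\xi=\sum_iD_iD_i\hin S\xi(0)=0.
\]

\emph{Step 2: a metric on the sphere.}
The metric $g_2=(1+\abs x^2)^{-2}g_1$ has curvature $R+4I\in\Int F$ at $0$. Let $g_*$ be a round metric on $S^n$ with curvature $tI\in\Int F$, written in normal coordinates $x$ about a point.
For small $\eta>0$ choose a slowly varying function $\chi$ of $\log\abs x$, with values in $[0,1]$, which equals $1$ near $0$, is supported in $\{\abs x<\eta\}$, and satisfies
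\[
\abs x\abs{D\chi}+\abs x^2\abs{D^2\chi}\le\eta.
\]
Both $g_2$ and $g_*$ are $\delta+O(\abs x^2)$. Hence the curvature of $\chi g_2+(1-\chi)g_*$ is within $O(\eta)$ of the segment joining $R+4I$ to $tI$.
This segment lies in $\Int F$. We fix $\eta$ so small that the glued metric has curvature in $\Int F$.

\emph{Step 3: restoring $g_1$ near $o$.}
Let $\theta:\R\to\R$ be smooth and convex, with $\theta(y)=0$ for $y\le\frac12$ and $\theta(y)=y-1$ for $y\ge\frac32$. For $0<s\le1$ and $0\le\eps\le1$ put
\[
\psi=1+s^2\theta(\abs x^2/s^2)+\eps\abs x^2,\qquad g_{s,\eps}=\chi\psi^{-2}g_1+(1-\chi)g_*.
\]
With $\mu=\theta'(\abs x^2/s^2)+\eps\in[0,2]$ we have
\[
0\le\psi-1\le\mu\abs x^2,\qquad D\psi=2\mu x,\qquad D^2\psi\ge2\mu\delta.
\]
So $\psi\nabla^2\psi\ge\mu g_1$ on a ball about $0$ which is independent of $s$ and $\eps$. There \eqref{conformal} and Lemma \ref{lemconvex} give
\[
\mathbf R_{\psi^{-2}g_1}\in\mathbf R_{g_1}+\mu\big(2I+O(\abs x^2)\big)+\Pc,
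\]
uniformly in $s$ and $\eps$. Since $I\in\Int\Pc$, there is a fixed ball $B$ about $0$ on which $\chi=1$ and $g_{s,\eps}$ has curvature in $\Int F$ for all $s$ and all $\eps>0$.
Outside $B$, the metrics $g_{s,\eps}$ converge smoothly to the metric of Step 2 as $s,\eps\to0$.
Hence $g_{s,\eps}$ has curvature in $\Int F$ everywhere if $s,\eps>0$ are small. Fix such an $s$ and take $g=g_{s,0}$, which equals $g_1$ near $o$.
\end{proof}

\begin{rem}
Step 2 is an instance of Gromov's local flexibility principle, see B\"ar and Hanke \cite{BH22}. That principle applies to open conditions, and Step 3 is needed because $R\in\partial F$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thmconverse}]
Theorem \ref{Hamilton} shows that (1) implies (2), and (2) implies (3) trivially. Assume (3), and let $R$, $\xi$, $g$ be as in Lemma \ref{lemmetric}.
By continuous dependence, the Ricci flow starting from $g$ has curvature in $F$ for a short time. So $\hin{\Rm(o,t)-R}\xi\ge0$, with equality at $t=0$.
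By \eqref{evolution},
\begin{equation}\label{inward}
\hin{Q(R)}\xi\ge0.
\end{equation}

Now let $S(t)$, $0\le t\le t_1$, solve Hamilton's ODE with $S(0)\in\Int F$. Let $d(t)$ be the distance from $S(t)$ to $\A\setminus F$, which is a Lipschitz function of $t$.
Consider a time $t$ at which $d$ is positive and differentiable. Let $R\in\partial F$ be closest to $S(t)$, and put $\xi=(S(t)-R)/d(t)$.
Then \eqref{inward} applies, with $\varrho=d(t)$. For $t'$ near $t$ we have $d(t')\le\hin{S(t')-R}\xi$, with equality at $t'=t$. Therefore
\[
d'(t)=\hin{Q(S(t))}\xi\ge\hin{Q(S(t))-Q(R)}\xi\ge-Cd(t),
\]
where $C$ is independent of $t\in[0,t_1]$. Hence $d$ stays positive. So $\Int F$ is invariant under the ODE, and so is its closure $F$.
\end{proof}

\section{Maximality of the isotropic curvature conditions}

By Theorem \ref{thmconverse}, we may work with Hamilton's ODE from now on. We begin with two algebraic lemmas.

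Put $m=n-4$, and let the indices $\alpha\ne\beta$ range from $5$ to $n$. Let $\Gamma\subset O(n)$ be the compact group generated by the rotations of the $e_1e_2$-plane, the changes of an even number
of signs of $e_1,\dots,e_4$, and the group $O(m)$ acting on $e_5,\dots,e_n$. By \eqref{Ilambda} and \eqref{complexframe}, the functionals $\mathcal I_\lambda$ of the standard frame are $\Gamma$-invariant.

If $R$ is fixed by $\Gamma$, the sign changes show that, up to the curvature symmetries, only $R_{ijij}$, $R_{1234}$, $R_{1342}$ and $R_{1423}$ can be nonzero.
Using the rotation by a right angle, the group $O(m)$ and the Bianchi identity, we see that $R$ is determined by
\begin{gather*}
\kappa=R_{1212},\qquad p=R_{1313}=R_{2323},\qquad q=R_{1414}=R_{2424},\qquad r=R_{3434},\\
f=\tfrac12R_{1234}=-R_{1342}=-R_{1423},\\
u=R_{1\alpha1\alpha}=R_{2\alpha2\alpha},\qquad v=R_{3\alpha3\alpha},\qquad w=R_{4\alpha4\alpha},\qquad z=R_{\alpha\beta\alpha\beta}.
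\end{gather*}
If $m\le1$, the variables which do not occur are set equal to zero and their equations below are omitted. In these terms
\begin{equation}\label{Ipqf}
\mathcal I_\lambda(R)=2(p+\lambda^2q-2\lambda f),\qquad\Ric(R)_{33}=2p+r+mv.
\end{equation}

\begin{lem}\label{lemFS}
For $0<\lambda\le1$, the $\Gamma$-invariant tensor $T_\lambda$ with
\[
(\kappa,p,q,r,f)=(4,\lambda^2,1,4\lambda^2,\lambda),\qquad u=v=w=z=0,
\]
belongs to $\Pc$ and satisfies $\mathcal I_\lambda(T_\lambda)=0$.
\end{lem}

\begin{proof}
The tensor $T_1$ is the curvature tensor of $\Com P^2\times\R^{m}$. Consider the six planes $\pi_1,\dots,\pi_6$ spanned by the pairs
\[
(e_1,e_2),\qquad(e_3,e_4),\qquad(e_1\pm e_3,\ e_2\pm e_4),\qquad(e_1\pm e_4,\ e_2\mp e_3).
\]
The identity of Cui and Sun \cite[Lemma 3.1]{CS17}, with $e_4$ replaced by $-e_4$, states that for every $R\in\A$
\[
2\sum_{s=1}^6K(\pi_s)=4(R_{1212}+R_{3434})+R_{1313}+R_{1414}+R_{2323}+R_{2424}+6R_{1234}.
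\]
The right-hand side is $\hin R{T_1}$. Hence $T_1=2\sum_sE_{\pi_s}\in\Pc$.
To check this directly, put $\omega=e_{12}+e_{34}$, $\eta_1=e_{12}-e_{34}$, $\eta_2=e_{13}+e_{24}$ and $\eta_3=e_{14}-e_{23}$.
The unit bivectors of the six planes are $\frac12(\omega\pm\eta_i)$, and
\begin{equation}\label{FSoperator}
T_1=3\,\omega\otimes\omega+\sum_{i=1}^3\eta_i\otimes\eta_i.
\end{equation}
The tensor $T_\lambda$ is the pull-back of $T_1$ by the linear map which multiplies $e_3$ by $\lambda$ and fixes the other $e_i$. This map commutes with $\Gamma$.
So $T_\lambda$ is $\Gamma$-invariant and lies in $\Pc$, and $\mathcal I_\lambda(T_\lambda)=0$ by \eqref{Ipqf}.
\end{proof}

\begin{lem}\label{lemODE}
Hamilton's ODE preserves the space of $\Gamma$-invariant tensors, and on this space it reads
\begin{equation}\label{system}
\begin{aligned}
\dot\kappa&=\kappa^2+p^2+q^2+6f^2+mu^2,\\
\dot p&=\kappa p+p^2-3f^2+qr+muv, &\dot r&=r^2+2pq+6f^2+mvw,\\
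\dot q&=\kappa q+q^2-3f^2+pr+muw, &\dot v&=v^2+2pu+rw+(m-1)vz,\\
\dot f&=\kappa f-(p+q)f+fr, &\dot w&=w^2+2qu+rv+(m-1)wz,\\
\dot u&=\kappa u+u^2+pv+qw+(m-1)uz,\quad &\dot z&=(m-1)z^2+2u^2+v^2+w^2.
\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
The first claim holds because $Q$ is equivariant. Write $K_{ij}=R_{ijij}$ and $(X,Y,Z)=(R_{1234},R_{1342},R_{1423})$. Formula \eqref{Q} gives
\begin{align*}
Q(R)_{ijij}&=K_{ij}^2+\sum_{l\ne i,j}K_{il}K_{jl}+c_{ij},\\
Q(R)_{1234}&=X(K_{12}+K_{34})+Z(K_{13}+K_{24})+Y(K_{14}+K_{23}).
\end{align*}
Here $c_{12}=c_{34}=X^2+2YZ$, $c_{13}=c_{24}=Y^2+2XZ$, $c_{14}=c_{23}=Z^2+2XY$, and $c_{ij}=0$ if $j\ge5$. Now insert $(X,Y,Z)=(2f,-f,-f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIC}]
Suppose that $F\not\subset\IC$. Then some $H\in F$ has $\mathcal I_1(H)<0$ in the standard frame.

\emph{Step 1: reduction to four variables.}
Let $U(2)$ be the unitary group of $\spn\{e_1,\dots,e_4\}$ for the complex structure $Je_1=e_2$, $Je_3=e_4$, and let $G=U(2)\times O(m)$.
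By \eqref{complexframe}, $\mathcal I_1$ is $G$-invariant. Since $F$ is convex, we may average $H$ and assume that it is fixed by $G$.
Under $G$ we have
\[
\Lambda^2\R^n=\spn\{e_{13}-e_{24},e_{14}+e_{23}\}\oplus\R\omega\oplus\spn\{\eta_1,\eta_2,\eta_3\}\oplus(\R^4\otimes\R^m)\oplus\Lambda^2\R^m,
\]
and the nonzero summands are irreducible and pairwise inequivalent. A $G$-invariant tensor acts on them by scalars $a,b,c,u,z$, and the Bianchi identity says that $2a+b=3c$.
Such a tensor is $\Gamma$-invariant, with
\[
\kappa=r=2c-a,\qquad p=q=\frac{c+a}2,\qquad f=\frac{c-a}2,\qquad v=w=u.
\]
It has $\mathcal I_1=4a$, and its Ricci curvature is $3c+mu$ on $\R^4$ and $4u+(m-1)z$ on $\R^m$.
The ODE preserves $G$-invariance, and \eqref{system} becomes
\begin{equation}\label{small}
\begin{aligned}
\dot a&=6ac-3a^2+mu^2,&\dot c&=3c^2+mu^2,\\
\dot u&=u\big(3c+u+(m-1)z\big),\qquad&\dot z&=(m-1)z^2+4u^2.
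\end{aligned}
\end{equation}
The tensor $T_1$ has $(a,c,u,z)=(0,2,0,0)$. Let $(a_0,c_0,u_0,z_0)$ be the coordinates of $H$, so that $a_0<0$.
By Lemma \ref{lemFS}, $F$ contains the tensor with coordinates $(a_0,\eps^{-1},u_0,z_0)$ for every small $\eps>0$.
The solution $R(t)$ with this initial value stays in $F$.

\emph{Step 2: blow-up in a Ricci flat direction.}
The function $c$ is positive and increasing. Put $(\hat a,\hat u,\hat z)=(a,u,z)/c$, and use the time $s=\int_0^tc\,dt$. Then \eqref{small} is equivalent to
\begin{align*}
\hat a'&=(1-\hat a)(3\hat a+m\hat u^2),&(\log c)'&=3+m\hat u^2,\\
\hat u'&=\hat u\big(\hat u+(m-1)\hat z-m\hat u^2\big),&\hat z'&=-3\hat z+(m-1)\hat z^2+4\hat u^2-m\hat u^2\hat z.
\end{align*}
The last two equations form a closed system. The function $\ell=(\hat u^2+\hat z^2)^{1/2}$ satisfies $(\ell^2)'\le2C\ell^3$ while $\ell\le1$, where $C=C(n)>0$.
Also $\ell(0)\le N\eps$, where $N=1+\abs{u_0}+\abs{z_0}$. So, for small $\eps$, the functions $\hat u,\hat z,c$ exist on $[0,s_1]$, with $s_1=(2CN\eps)^{-1}$, and $\ell\le2N\eps$ there.

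Take $\eps$ so small that $4mN^2\eps\le\abs{a_0}$. Whenever $s\le s_1$ and $\hat a\le\eps a_0$, we then have $m\hat u^2\le-\hat a$, and hence
\[
\hat a'\le2\hat a(1-\hat a)<0.
\]
Since $\hat a(0)=\eps a_0$, this inequality holds on $[0,s_1]$ as long as $\hat a$ exists. It says that the negative function $\log\frac{-\hat a}{1-\hat a}$ has derivative at least $2$.
Fix $\eps$ so small that
\[
\frac12\log\Big(1+\frac1{\eps\abs{a_0}}\Big)<s_1.
\]
Then $\hat a\to-\infty$ before the time $s_1$, while $c,u,z$ stay bounded. Thus $a\to-\infty$, and $R(t)/\abs a$ converges to the tensor with coordinates $(-1,0,0,0)$.
This is a nonzero element of $\mathcal W$. By Lemma \ref{lemconvex}(3),
\[
F+\mathcal W=F.
\]

\emph{Step 3: the traceless Ricci directions.}
For cones this step is the main theorem of Richard and Seshadri \cite{RS15}. We give an argument which covers all $F$.
Let $0\ne W\in\mathcal W$. The operator $(\mathring W\rho)_{ik}=\sum W_{i\beta k\gamma}\rho_{\beta\gamma}$ on symmetric two-tensors is self-adjoint and nonzero, and $\mathring W\delta=0$.
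After multiplying $W$ by a real number, we find a traceless $\rho\ne0$ with $\mathring W\rho=\rho$.

Suppose that $\xi$ supports $F$ at $R$. Then $\xi\perp\mathcal W$, and $\xi$ supports $F$ at $R+sW$ for all $s\in\R$. By \eqref{RicQ}, $Q(W)\in\mathcal W$. So \eqref{tangent} gives
\[
0\le\hin{Q(R+sW)}\xi=\hin{Q(R)}\xi+2s\hin{Q(R,W)}\xi\quad\text{for all }s\in\R,
\]
and $\hin{Q(R,W)}\xi=0$. By \eqref{tangent} again, the linear equation $\dot R=2Q(R,W)$ leaves $F$ invariant.
By \eqref{RicQ}, its solutions satisfy $\frac d{dt}\Ric=\mathring W\Ric$.

Choose $N$ so large that $NI+\rho\kn\delta\in F$, and take this tensor as the initial value. At time $t$ the solution equals $NI+e^t\rho\kn\delta$ modulo $\mathcal W$.
So $NI+e^t\rho\kn\delta\in F$ for all $t\ge0$, and Lemma \ref{lemconvex}(3) gives $F+\mathcal Z=F$.
Membership in $F$ therefore depends only on the scalar curvature. As $F$ is closed, proper and stable under adding positive multiples of $I$, it is a half-space of the form stated in the theorem.
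\end{proof}

For Theorem \ref{thmIC1} we perturb a large multiple of $E_{12}$ instead of $T_1$. The variables $p,q,f,u$ then grow at the same rate as $\kappa$ to first order, so the outcome is decided by the quadratic terms.
These form the system in the next lemma.

\begin{lem}\label{lemmodel}
Let $\lambda>0$. Consider a maximal solution of
\begin{equation}\label{model}
p'=p^2-3f^2,\qquad q'=q^2-3f^2,\qquad f'=-(p+q)f,\qquad u'=u^2,
\end{equation}
whose initial value satisfies $p_0+\lambda^2q_0<2\lambda f_0$ and $q_0-p_0>\abs{u_0}$. Then $p<0$ at some positive time.
\end{lem}

\begin{proof}
Suppose that $p\ge0$ on the whole interval of existence $[0,s_1)$. Put $d=q-p$ and $D=pq-f^2$. Then
\[
d'=(p+q)d,\qquad D'=(p+q)D.
\]
So $d>0$, $q>0$ and $d'\ge d^2$. Hence $s_1\le1/d_0$, and $u$ is bounded on $[0,s_1)$ because $\abs{u_0}<d_0$.
From $2\lambda\sqrt{p_0q_0}\le p_0+\lambda^2q_0<2\lambda f_0$ we get $D_0<0$. With $h=d/d_0\ge1$ we have $D=D_0h$ and $f=f_0/h$. Therefore
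\[
0\le p^2\le pq=f_0^2h^{-2}+D_0h\le f_0^2-\abs{D_0}h.
\]
Thus $h$ and $p$ are bounded, and so are $q$ and $f$. This contradicts the maximality of the finite time $s_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIC1}]
Suppose that $F\not\subset\ICa$. Then some $H\in F$ has $\mathcal I_\lambda(H)<0$ in the standard frame, and by continuity we may take $0<\lambda<1$.
After averaging, $H$ is fixed by $\Gamma$. By Lemma \ref{lemFS}, adding $NT_\lambda$ with $N>0$ keeps $H$ in $F$ and does not change $\mathcal I_\lambda(H)$ or $u$, while it increases $q-p$ by $N(1-\lambda^2)$.
So we may assume that the components $x_0=(p_0,q_0,f_0,u_0)$ of $H$ satisfy the hypotheses of Lemma \ref{lemmodel}.
Write \eqref{model} as $x'=B(x)$. Let $x_*=(p_*,q_*,f_*,u_*)$ be its solution with initial value $x_0$, and choose $s_*>0$ with $p_*(s_*)<0$.

For small $\eps>0$, the solution $R(t)$ of Hamilton's ODE with
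\[
R(0)=H+(\eps^{-1}-H_{1212})E_{12}
\]
stays in $F$. Along it $\kappa\ge\eps^{-1}$. Introduce the variables
\[
x=\frac{(p,q,f,u)}{\eps\kappa},\qquad y=\frac{(r,v,w,z)}{\eps\kappa},\qquad s=\eps\int_0^t\kappa\,dt.
\]
The initial values $x_0,y_0$ do not depend on $\eps$, and \eqref{system} is equivalent to
\begin{equation}\label{slowfast}
\begin{aligned}
x'&=B(x)+B_1(x,y)-\eps\gamma(x)x,\\
y'&=-\eps^{-1}y+B_2(x,y)-\eps\gamma(x)y,\\
(\log\kappa)'&=\eps^{-1}+\eps\gamma(x).
\end{aligned}
\end{equation}
Here $B_1$ is bilinear, $B_2$ is quadratic, and $\gamma$ is a nonnegative quadratic form. None of them depends on $\eps$.

Let $N_1=1+\abs{y_0}+\max_{[0,s_*]}\abs{x_*}$. Consider an interval $[0,s']\subset[0,s_*]$ on which $\abs x,\abs y\le N_1$.
In what follows, $C$ is independent of $\eps$ and $s'$. The second equation in \eqref{slowfast} gives
\[
\abs{y(s)}\le\abs{y_0}e^{-s/\eps}+C\eps.
\]
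Hence $\int_0^{s'}\abs{x'-B(x)}\,ds\le C\eps$, and Gronwall's inequality gives $\abs{x-x_*}\le C\eps$.
For small $\eps$ these estimates imply $\abs x,\abs y<N_1$. So the solution exists, and the estimates hold, on all of $[0,s_*]$.

At $s=s_*$ we have $x\to x_*(s_*)$ and $y\to0$ as $\eps\to0$, while $\eps\kappa\ge e^{s_*/\eps}$. By \eqref{Ipqf}, the corresponding elements of $F$ satisfy
\[
\Ric_{33}=\eps\kappa\,\big(2p_*(s_*)+o(1)\big)\longrightarrow-\infty.
\]
This contradicts the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corsphere}]
Let $Z\in\Pc\subset F$ be the curvature tensor of $S^{n-1}\times S^1$, with flat direction $e_n$. Suppose that $Z\notin\Int F$.
Then a nonzero linear functional is nonnegative on $F$ and vanishes at $Z$. It is positive at $I\in\Int F$.
Its average over $O(n-1)$ has the same three properties, and is a linear combination of $\scal$ and $\Ric_{nn}$. So the average is a positive multiple of $\Ric_{nn}$.
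Hence $\Ric\ge0$ on $F$, and (1) follows from Theorem \ref{thmIC1} and Theorem \ref{Brendle}.
The two cases exclude each other, since $S^{n-1}\times S^1$ has infinite fundamental group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corlost}]
Consider the $G$-invariant tensor with $(a,b,c,u,z)=(-1,11,3,3,3)$. It is $3$-positive.
The self-dual part in $\Lambda^2\R^4$ of a real decomposable unit bivector has squared norm at most $\frac12$, so all sectional curvatures of this tensor are at least $3-4\cdot\frac12=1$.
Thus it belongs to $F$, but $\mathcal I_1=-4$. By Theorem \ref{thmIC}, $F$ is not preserved, and so statement (3) of Theorem \ref{thmconverse} fails.
\end{proof}

\section{An invariant cone beyond nonnegative complex sectional curvature}

We now prove Theorem \ref{thmIC2}. We use one more linear image of the Fubini--Study tensor, chosen this time so that neither vector of the complex frame is isotropic.

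Let $H_0$ be the pull-back of $T_1+\sum_{i<j,\ j\ge5}E_{ij}$ by the linear map which divides $e_1$ and $e_3$ by $2$ and fixes the other $e_i$.
By \eqref{FSoperator}, $H_0$ is a nonnegative operator, and its kernel in $\Lambda^2\Com^n$ is
\[
V=\spn\{\sigma,\bar\sigma\},\qquad\sigma=\tfrac15(2e_1+\sqrt{-1}e_2)\wedge(2e_3+\sqrt{-1}e_4).
\]
Let $\mathcal D$ be the compact set of decomposable elements of $\Lambda^2\Com^n$ of Hermitian length one.
Since $\sigma\wedge\bar\sigma\ne0$, the only $\tau\in\mathcal D$ with $H_0(\tau)=0$ are the unit multiples of $\sigma$ and $\bar\sigma$.
In particular $H_0$ has positive sectional curvature.

If $\tau\in\mathcal D$ and $\tau\wedge\bar\tau\ne0$, the real and imaginary parts of the vectors in the plane of $\tau$ span a four-dimensional subspace of $\R^n$.
Let $*\tau$ be the Hodge dual of $\tau$ in this subspace. It is defined up to sign, and $[\tau,*\tau]=0$. We have
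\[
\hin\sigma\sigma=\tfrac9{25}\ne0,\qquad\hin{*\sigma}\sigma=0,\qquad\hin{*\sigma}{\bar\sigma}\ne0.
\]
Hence the zero set of $H_0$ in $\mathcal D$ has a compact neighborhood $\mathcal U\subset\mathcal D$ such that
\[
\Lambda^2\Com^n=V^\perp\oplus\spn\{\tau,*\tau\}=V^\perp\oplus\spn\{\tau,\bar\tau\}\quad\text{for all }\tau\in\mathcal U.
\]
By compactness, there is a constant $C$ such that every Hermitian form $M\ge0$ on $\Lambda^2\Com^n$ and every $\tau\in\mathcal U$ satisfy
\begin{align}
\tr M&\le C\big(\tr(MH_0)+M(\tau)+M(*\tau)\big),\label{trace1}\\
\tr M&\le C\big(\tr(MH_0)+M(\tau)+M(\bar\tau)\big).\label{trace2}
\end{align}
Here we used that $H_0$ is positive definite on $V^\perp$.

For $A\in\ICb$ and $\tau\in\mathcal D$ with $A(\tau)=0$, put $M_\tau=\ad_\tau^*A\ad_\tau$, so that $M_\tau(\phi)=A([\tau,\phi])$. Wilking \cite{Wil13} observed that
\begin{equation}\label{Wilking}
M_\tau\ge0,\qquad(A\#A)(\tau)\ge0.
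\end{equation}
We recall his argument. The function $\zeta\mapsto A(e^{\zeta\ad_\phi}\tau)$ on $\Com$ has a minimum at $0$, and its derivative $\partial_\zeta\partial_{\bar\zeta}$ there is $M_\tau(\phi)$.
So $A\ge0$ on the image of $\ad_\tau$, and likewise on the image of $\ad_{\bar\tau}$. The latter contains the image of $M_\tau$. Hence $2(A\#A)(\tau)=\tr(M_\tau A)\ge0$.

Put $H=H_0-\eps I$. By an \emph{average} we mean a functional $\Xi(R)=\sum_iw_iR(\tau_i)$ on symmetric operators, with finitely many $\tau_i\in\mathcal D$, $w_i>0$ and $\sum_iw_i=1$.

\begin{lem}\label{lemcross}
For all sufficiently small $\eps>0$, every average $\Xi$ with $\Xi(H)=0$ has the following properties:
\begin{enumerate}
\item if $A\in\ICb$ and $\Xi(A)=0$, then $\Xi(A\#H)\ge0$;
\item if $O\in O(n)$ and $\Xi(O\cdot H)=0$, then $\Xi((O\cdot H)\#H)\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $A(\tau_i)=0$ for all $i$. By \eqref{sharp} and \eqref{Wilking}, the numbers
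\[
t_i=\tr M_{\tau_i}=2(A\#I)(\tau_i),\qquad h_i=\tr(M_{\tau_i}H_0)=2(A\#H_0)(\tau_i)
\]
are nonnegative. Put $h=\sum_iw_ih_i$. Since $\Xi(H_0)=\eps$ and $H_0$ has a positive lower bound on $\mathcal D\setminus\mathcal U$, the $\tau_i$ in $\mathcal U$ carry at least half of the weight when $\eps$ is small.
So there is an index $j$ with $\tau_j\in\mathcal U$ and $h_j\le2h$.
The form $M_{\tau_j}$ vanishes at $\tau_j$ and at $*\tau_j$. Hence \eqref{trace1} gives $t_j\le Ch_j\le2Ch$.
For every $i$ we have
\[
M_{\tau_i}(\tau_j)=M_{\tau_j}(\tau_i)\le t_j,\qquad M_{\tau_i}(\bar\tau_j)=M_{\tau_j}(\bar\tau_i)\le t_j.
\]
So \eqref{trace2} gives $t_i\le Ch_i+4C^2h$. Therefore
\[
2\,\Xi(A\#H)=h-\eps\sum_iw_it_i\ge\big(1-\eps(C+4C^2)\big)h\ge0
\]
for small $\eps$.

(2) On the compact space $O(n)\times\mathcal D$ consider the continuous functions
\[
\Phi=((O\cdot H_0)\#H_0)(\tau),\qquad\Psi=(O\cdot H_0)(\tau)+H_0(\tau)\ge0.
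\]
Suppose that $\Psi(O,\tau)=0$, and take $A=O\cdot H_0$. Then $\tau$ is a multiple of $\sigma$ or $\bar\sigma$. Its self-dual and anti-self-dual parts are both nonzero, so $\ad_\tau$ has rank at least $4$.
As $A\ge0$ has a two-dimensional kernel, $M_\tau\ne0$. By \eqref{trace1}, $2\Phi=\tr(M_\tau H_0)>0$.
Thus $\Phi>0$ on the zero set of $\Psi$, and so $\Phi\ge c_1-c_2\Psi$ everywhere, for some positive constants $c_1,c_2$.
Since $\Xi(H_0)=\Xi(O\cdot H_0)=\eps$, we obtain
\[
\Xi((O\cdot H_0)\#H_0)\ge c_1-2c_2\eps.
\]
Replacing $H_0$ by $H$ changes the left-hand side by at most a fixed multiple of $\eps$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmIC2}]
Fix $\eps>0$ so small that Lemma \ref{lemcross} applies and $H$ has positive sectional curvature. Let $F$ be the convex cone generated by $\ICb$ and the $O(n)$-orbit of $H$.
It is generated by a compact set of tensors of scalar curvature one, so it is closed. Its elements have nonnegative sectional curvature, and $F\ne\ICb$ because $H(\sigma)=-\eps$.

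We verify \eqref{tangent} for $Q$. Let $\xi\ne0$ support $F$ at
\[
R=A+\sum_js_jH_j,\qquad A\in\ICb,\quad s_j>0,\quad H_j\in O(n)\cdot H.
\]
Since $F$ is a cone, $\hin\cdot\xi$ is nonnegative on $F$ and vanishes at $R$. The dual cone of $\ICb$ is generated by the functionals $S\mapsto S(\tau)$, $\tau\in\mathcal D$,
which form a compact set and take the value $1$ at $I$. So, after scaling, $\hin\cdot\xi$ is the restriction to $\A$ of an average $\Xi$.
We have $\Xi(A)=0$, and $\Xi(H_j)=0$ for all $j$. Therefore
\[
\hin{Q(R)}\xi=\Xi(R^2)+\Xi(A\#A)+2\sum_js_j\,\Xi(A\#H_j)+\sum_{j,k}s_js_k\,\Xi(H_j\#H_k)\ge0.
\]
Indeed, $R^2$ is a nonnegative operator, the second term is nonnegative by \eqref{Wilking}, and the remaining terms are nonnegative by Lemma \ref{lemcross} and $O(n)$-equivariance.
By Theorem \ref{Hamilton}, $F$ is preserved.
\end{proof}

\begin{rem}
Inequality \eqref{trace1} depends on $\hin\sigma\sigma\ne0$. The bivectors in \eqref{complexframe} have square zero, and this is the point at which the construction fails for $\ICa$, as it must by Theorem \ref{thmIC1}.
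\end{rem}

\begin{thebibliography}{99}

\bibitem{BGI20} E. Bahuaud, C. Guenther and J. Isenberg, \emph{Convergence stability for Ricci flow}, J. Geom. Anal. \textbf{30} (2020), 310--336.

\bibitem{BH22} C. B\"ar and B. Hanke, \emph{Local flexibility for open partial differential relations}, Comm. Pure Appl. Math. \textbf{75} (2022), 1377--1415.

\bibitem{BK23} R. G. Bettiol and A. M. Krishnan, \emph{Ricci flow does not preserve positive sectional curvature in dimension four}, Calc. Var. Partial Differential Equations \textbf{62} (2023), Paper No. 13.

\bibitem{BW07} C. B\"ohm and B. Wilking, \emph{Nonnegatively curved manifolds with finite fundamental groups admit metrics with positive Ricci curvature}, Geom. Funct. Anal. \textbf{17} (2007), 665--681.

\bibitem{BW08} C. B\"ohm and B. Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. \textbf{167} (2008), 1079--1097.

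\bibitem{Bre08} S. Brendle, \emph{A general convergence result for the Ricci flow in higher dimensions}, Duke Math. J. \textbf{145} (2008), 585--601.

\bibitem{Bre10} S. Brendle, \emph{Ricci flow and the sphere theorem}, Graduate Studies in Mathematics 111, Amer. Math. Soc., 2010.

\bibitem{Bre19} S. Brendle, \emph{Ricci flow with surgery on manifolds with positive isotropic curvature}, Ann. of Math. \textbf{190} (2019), 465--559.

\bibitem{BS09} S. Brendle and R. Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. \textbf{22} (2009), 287--307.

\bibitem{CCS77} K. N. Chueh, C. C. Conley and J. A. Smoller, \emph{Positively invariant regions for systems of nonlinear diffusion equations}, Indiana Univ. Math. J. \textbf{26} (1977), 373--392.

\bibitem{CS17} Q. Cui and L. Sun, \emph{Some sharp differential sphere theorems for nonnegative scalar curvature manifolds}, arXiv preprint, 2017.

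\bibitem{GZ24} D. Gonz\'alez-\'Alvaro and M. Zarei, \emph{Positive intermediate curvatures and Ricci flow}, Proc. Amer. Math. Soc. \textbf{152} (2024).

\bibitem{GMS13} H. A. Gururaja, S. Maity and H. Seshadri, \emph{On Wilking's criterion for the Ricci flow}, Math. Z. \textbf{274} (2013), 471--481.

\bibitem{Ham82} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982), 255--306.

\bibitem{Ham86} R. S. Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. \textbf{24} (1986), 153--179.

\bibitem{Ham97} R. S. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. \textbf{5} (1997), 1--92.

\bibitem{Kar70} H. Karcher, \emph{A short proof of Berger's curvature tensor estimates}, Proc. Amer. Math. Soc. \textbf{26} (1970), 642--644.

\bibitem{Max11} D. M\'aximo, \emph{Non-negative Ricci curvature on closed manifolds under Ricci flow}, Proc. Amer. Math. Soc. \textbf{139} (2011), 675--685.

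\bibitem{MM88} M. J. Micallef and J. D. Moore, \emph{Minimal two-spheres and the topology of manifolds with positive curvature on totally isotropic two-planes}, Ann. of Math. \textbf{127} (1988), 199--227.

\bibitem{Ngu10} H. T. Nguyen, \emph{Isotropic curvature and the Ricci flow}, Int. Math. Res. Not. IMRN (2010), 536--558.

\bibitem{Ni04} L. Ni, \emph{Ricci flow and nonnegativity of sectional curvature}, Math. Res. Lett. \textbf{11} (2004), 883--904.

\bibitem{NW07} L. Ni and J. Wolfson, \emph{Positive complex sectional curvature, Ricci flow and the differential sphere theorem}, arXiv:0706.0332.

\bibitem{Ric14} T. Richard, \emph{Curvature cones and the Ricci flow}, arXiv:1411.5636.

\bibitem{RS15} T. Richard and H. Seshadri, \emph{Noncoercive Ricci flow invariant curvature cones}, Proc. Amer. Math. Soc. \textbf{143} (2015), 2661--2674; arXiv:1308.1190.

\bibitem{RS16} T. Richard and H. Seshadri, \emph{Positive isotropic curvature and self-duality in dimension 4}, Manuscripta Math. \textbf{149} (2016), 443--457; arXiv:1311.5256.

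\bibitem{Wil13} B. Wilking, \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math. \textbf{679} (2013), 223--247.

\end{thebibliography}

\end{document}
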